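\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{defi}[thm]{Definition}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rk}[thm]{\bf Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\e}{\varepsilon}
\newcommand{\M}{\mathcal{M}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\bv}{\mathbf{v}}
\newcommand{\Ot}{\widetilde{O}}
\newcommand{\Av}{\operatorname{Av}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\gap}{\operatorname{gap}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\step}[1]{\medskip\noindent{\bf Step #1}}

\begin{document}

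\title[Gross-Pitaevskii vortices and sound]{Dynamics of Gross-Pitaevskii Vortices on Surfaces in the Presence of Sound}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the Gross-Pitaevskii equation on a closed oriented surface of any genus as the core size $\e$ tends to zero. We derive the point-vortex law for initial data that are not almost energy minimizing, the excess energy being carried by sound waves. For the round sphere and for a generic metric, the law holds up to the first collision, however large the energy of the sound. This applies to every acoustic profile of class $H^s$, $s>2$, and to a residual set of finite-energy profiles. For an arbitrary metric the law holds for a time inversely proportional to the $H^3$ norm of the profile. On $S^2$ we obtain an algebraic rate of convergence and allow an excess energy of order $|\ln\e|^2$, which is much larger than the energy of the vortices.
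\end{abstract}

\maketitle

\section{Introduction}

A superfluid carries two kinds of excitations, quantized vortices and sound. Rigorous derivations of the point-vortex law from the Gross-Pitaevskii equation have dealt with solutions in which the second kind is asymptotically absent. On a closed surface this is a real restriction, because sound is not damped and cannot escape. The purpose of this article is to show that the law survives when the vortices are immersed in sound waves of large energy.

Let $(\M,g)$ be a smooth, closed, connected, oriented surface. For $u:\M\to\mathbb C$ we consider the Ginzburg-Landau energy
\[
E_\e(u)=\int_{\M}\frac{|\nabla u|^2}{2}+\frac{(1-|u|^2)^2}{4\e^2}\,dv_g
\]
and the Gross-Pitaevskii equation
\begin{equation}\label{GP}
\left\{\begin{array}{ll}
iu^\e_t-\Delta u^\e=\dfrac{u^\e}{\e^2}(1-|u^\e|^2)&\mbox{in }\M\times\R_+,\\[2mm]
u^\e=u^\e_0&\mbox{on }\M\times\{t=0\}.
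\end{array}\right.
\end{equation}
Up to $o(1)$, a map with $n$ vortices of degree $\pm1$ has energy at least $n\pi|\ln\e|+n\gamma+W$, where $\gamma$ is the core constant and $W$ is the renormalized energy of Bethuel, Brezis and H\'elein \cite{BBH}; see \cite{B,IJ} for surfaces. The data are called almost energy minimizing if
\begin{equation}\label{aem}
E_\e(u_0^\e)\le n\pi|\ln\e|+n\gamma+W+o(1).
\end{equation}

Under \eqref{aem}, the vortices follow the Hamiltonian flow of $W$. In flat geometries this is due to Colliander and Jerrard \cite{CJ} and Lin and Xin \cite{LX}. It was made quantitative in \cite{JS2}, and extended to the whole plane in \cite{BJS} and to nonzero momentum on the flat torus in \cite{ZBJ}. Particular planar solutions are described to high order in \cite{PJM}. Chen and Sternberg \cite[Theorem 4.4]{CS} proved the law on simply connected closed surfaces, again under \eqref{aem} (the constant $n\gamma$ is not displayed there). Their theorem is our starting point.

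For equations with damping, \eqref{aem} can be relaxed \cite{KMMS}. For the conservative flow we know of no derivation of the point-vortex law with an excess energy that does not vanish. Sound passing through vortices is described in \cite{LX}, but for times of order $\e$, during which the vortices do not move. An excess $o(|\ln\e|)$ is allowed in the inhomogeneous problem of \cite{JSm}, on a time scale too short for the vortices to interact.

Here we replace \eqref{aem} by
\begin{equation}\label{aem2}
E_\e(u_0^\e)\le n\pi|\ln\e|+n\gamma+W+\tfrac12\|A_0\|_{L^2}^2+o(1).
\end{equation}
The \emph{acoustic profile} $A_0=(f_0,\nabla\phi_0)$ consists of the weak limit of $(|u_0^\e|^2-1)/(\sqrt2\e)$ and the gradient part of the weak limit of the current. The model case is
\[
u_0^\e=(1+\sqrt2\,\e f_0)^{1/2}e^{i\phi_0}w^\e,
\]
where $w^\e$ is almost energy minimizing and $f_0,\phi_0$ are arbitrary smooth functions. The sound then has a velocity field of order one, which oscillates with frequency of order $1/\e$ and does not decay.

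Our main result is Theorem \ref{main}. Call $g$ \emph{nonresonant} if no three positive eigenvalues of $-\Delta$, equal or not, satisfy $\sqrt\lambda+\sqrt{\lambda'}=\sqrt{\lambda''}$. For such metrics the point-vortex law holds under \eqref{aem2} up to the first collision, for all $A_0\in H^s$ with $s>2$ and for a residual set of $A_0\in L^2$. No smallness is required. For an arbitrary metric it holds on every collision-free interval $[0,T]$ with $T\|A_0\|_{H^3}\le c_0$. The genus is arbitrary in both cases. The theorem of Chen and Sternberg is the case of genus zero and $A_0=0$.

In Section 3 we describe the limiting dynamics. In positive genus the vortices are coupled to a harmonic vector field, as they are for the Euler equations \cite{GGK} and for the Ginzburg-Landau heat flow of tangent vector fields \cite{CaS}. The sound obeys an averaged equation. Filtering fast waves and inserting them in a modulated energy is a standard method for low Mach number limits \cite{Sch,Ma}, and it was applied to quantum hydrodynamics without point vortices in \cite{DM}.

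Section 4 contains the static estimates. They rest on the refined Jacobian estimates of Jerrard and Spirn \cite{JS1,JS2}.

In Section 5 we prove the motion law by a Gronwall argument in the spirit of \cite{CJ}. The new difficulty is that the sound strains each vortex core at a rate of order one, while the core holds a stress of order $|\ln\e|$. The resulting work has to be computed up to $o(1)$. We do this on time intervals that contain many acoustic periods but on which the vortices hardly move. The trace of the stress is twice the energy density, so compression acts on a nearly constant quantity and averages out. Shear is cancelled by a small oscillating divergence-free field centered at the vortex. Its cost involves only second moments of the Jacobian, which are small enough to absorb the frequency $1/\e$. This is the content of Proposition \ref{onestep}.

In Section 6 we show that the round sphere and generic metrics are nonresonant. On $S^2$ we then let the amplitude of the sound grow like $|\ln\e|$ and obtain a rate $\e^\alpha$, see Theorem \ref{large}.

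\section{Notation}

Integrals are over $\M$ with respect to $dv_g$ unless otherwise indicated. A dot denotes the metric or the real inner product of $\mathbb C$, and a colon the inner product of $2$-tensors. We write $X^\perp$ for the clockwise rotation of $X$ by $\pi/2$, $B_r(a)$ for a geodesic ball, and $E_\e(u;\Omega)$ for the energy in $\Omega$. A vector field is harmonic if it is free of divergence and curl. Every divergence-free field has the form $\nabla^\perp\eta+k$ with $k$ harmonic.

A \emph{pair} $\Psi=(f,X)$ consists of a function and a vector field. We write $\la\cdot,\cdot\ra$ and $\|\cdot\|$ for the $L^2$ product and norm. We put $\|\Psi\|_s=\|(1-\Delta)^{s/2}\Psi\|$, using the Hodge Laplacian on vector fields, and we let $\|\cdot\|_*$ be the norm dual to $W^{1,\infty}$. The product of two pairs is the symmetric tensor
\[
(f,X)\odot(f',X')=\tfrac12(X\otimes X'+X'\otimes X)+\tfrac12ff'g .
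\]

For $u\in H^1(\M;\mathbb C)$ we set
\[
\sigma(u)=\frac{|u|^2-1}{\sqrt2\,\e},\qquad j(u)=(iu)\cdot\nabla u,\qquad Y(u)=(\sigma(u),j(u)),
\]
\[
S(u)=\nabla u\otimes\nabla u+\tfrac12\sigma(u)^2g,\qquad
\la J(u),\eta\ra=\frac12\int j(u)\cdot\nabla^\perp\eta .
\]
Thus $\frac12\operatorname{tr}S(u)$ is the energy density, $J(u)$ is the Jacobian, and $\|J(u)\|_{L^1}\le E_\e(u)$. The projection of $j(u)$ onto the harmonic fields is $h(u)$.

The acoustic operator is $L(f,X)=(\dv X,\nabla f)$. The group $e^{\tau L}$ is unitary for each norm $\|\cdot\|_s$. It fixes the pairs $(0,X)$ with $\dv X=0$, whose orthogonal complement is
\[
\cH=\{(f,\nabla\phi):f\in L^2,\ \phi\in H^1\}.
\]
The spectrum of $L$ is $i\Sigma$, where $\Sigma$ is the set of numbers $\pm\sqrt\lambda$ with $\lambda\ge0$ an eigenvalue of $-\Delta$. Let $\Pi_\lambda$ be the projection onto the $\lambda$-eigenspace of $-L^2$ in $\cH$. For $N\ge1$ let $P_N=\sum_{\lambda\le N^2}\Pi_\lambda$, with range $\cH_N$. Elements of $\bigcup_N\cH_N$ are called \emph{finite}. We let $\gap_N$ be the smallest of $1$ and the nonzero numbers $|\omega_1+\omega_2+\omega_3|$ with $\omega_i\in\Sigma$, $|\omega_i|\le2N+1$. The mean value of an almost periodic function of $\tau$ is denoted by $\Av$. Along solutions of \eqref{GP}, $\tau$ is the fast time $\sqrt2\,t/\e$.

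We fix degrees $d_1,\dots,d_n\in\{\pm1\}$ with sum zero, a number $s>2$ and a number $K\geq1$. Constants $C$, and those implicit in $O(\cdot)$, depend only on $\M,g,n,s,K$. We use the scales
\[
\delta=\e^{1/30},\qquad \ell=\delta^{18},\qquad\mbox{so that}\quad \e/\ell=\delta^{12}.
\]
Finally, $\nu>0$ is a small constant, and $\Ot(x)$ is a quantity bounded by $\e^{-C\nu}x$ with $C$ independent of $\nu$. Only finitely many such estimates occur, so we can fix $\nu$ such that every factor $\e^{-C\nu}$ is at most $\delta^{-1/31}$. In particular $\Ot(\delta)\le\e^{1/31}$. We always take $\e$ small, so that constants and $|\ln\e|$ are $\Ot(1)$.

\section{Point Vortices and Sound Waves on a 2-Manifold}

Let $G$ be the symmetric Green function, $-\Delta G(\cdot,y)=\delta_y-1/|\M|$, and let
\[
G_{\rm reg}(x,y)=G(x,y)+\frac1{2\pi}\ln\dist(x,y).
\]
This function is $C^{1,1}$ near the diagonal, and its restriction to the diagonal is smooth. Indeed, if $g=e^{2\zeta}|dx|^2$ locally, then $G+\frac1{2\pi}\ln|x-y|$ is smooth, and $\dist^2-e^{\zeta(x)+\zeta(y)}|x-y|^2$ is smooth and vanishes to fourth order on the diagonal.

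A \emph{state} $z=(a,h)$ consists of distinct points $a_1,\dots,a_n$ and a harmonic field $h$. Let $\cK_K$ be the compact set of states with $\dist(a_i,a_j)\ge1/K$ for $i\ne j$ and $\|h\|\le K$. We define
\[
\mu_a=\pi\sum_id_i\delta_{a_i},\qquad\psi_a=2\pi\sum_id_iG(\cdot,a_i),\qquad v_z=\nabla^\perp\psi_a+h,
\]
\[
W(z)=2\pi^2\sum_{i\ne j}d_id_jG(a_i,a_j)+2\pi^2\sum_iG_{\rm reg}(a_i,a_i)+\tfrac12\|h\|^2,
\]
\[
E_*(z)=n\pi|\ln\e|+n\gamma+W(z),\qquad \M_\delta=\M\setminus\bigcup_iB_\delta(a_i).
\]
The field $v_z$ is divergence-free, and $\int v_z\cdot(\nabla^\perp\eta+k)=2\la\mu_a,\eta\ra+\la h,k\ra$ for Lipschitz $\eta$ and harmonic $k$. Near $a_i$ we have $\psi_a=-d_i\ln r_i+\psi_i$, where $r_i=\dist(\cdot,a_i)$ and $\psi_i\in C^{1,1}$. The regular part of $v_z$ at $a_i$ is
\[
V_i=\nabla^\perp\psi_i(a_i)+h(a_i)=\frac{d_i}{2\pi}\nabla^\perp_{a_i}W+h(a_i),
\]
the derivative being taken with $h$ fixed.

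The point-vortex system is
\begin{equation}\label{ode}
\dot a_i=-2V_i,\qquad \la\dot h,k\ra=-4\pi\sum_id_iV_i^\perp\cdot k(a_i)\quad\mbox{for all harmonic }k.
\end{equation}
Equivalently, for every smooth divergence-free $X$,
\begin{equation}\label{odeweak}
\frac d{dt}\int v_z\cdot X=-4\pi\sum_id_iV_i^\perp\cdot X(a_i).
\end{equation}
In genus zero we have $h=0$, and \eqref{ode} is the law $d_i\dot a_i=-\frac1\pi\nabla_{a_i}^\perp W$ of \cite{CS}. We denote the flow of \eqref{ode} by $\Phi_t$. It conserves $W$, because
\[
\dot W=\sum_i2\pi d_i\big(V_i-h(a_i)\big)\cdot(-2V_i^\perp)-4\pi\sum_id_iV_i^\perp\cdot h(a_i)=0.
\]
The right side of \eqref{odeweak} arises as follows.

\begin{prop}\label{pv}
If $z\in\cK_{2K}$ and $X$ is smooth and divergence-free, then
\[
\int_{\M_\delta}v_z\otimes v_z:\nabla X=2\pi\sum_id_iV_i^\perp\cdot X(a_i)+O(\delta\|X\|_{C^1}).
\]
\end{prop}

\begin{proof}
Write $v=v_z$. The tensor $v\otimes v-\frac12|v|^2g$ is divergence-free in $\M_\delta$. Hence the integral equals
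\[
\sum_i\int_{\partial B_\delta(a_i)}\tfrac12|v|^2X\cdot\mathbf n-(v\cdot\mathbf n)(v\cdot X),
\]
where $\mathbf n$ is the outer normal of the ball. On the $i$th circle $v=-d_i\mathbf n^\perp/\delta+V$ with $V=\nabla^\perp\psi_i+h$ Lipschitz. The integrand is therefore
\[
\frac{X\cdot\mathbf n}{2\delta^2}+\frac{d_i}\delta V^\perp\cdot X+O(|X|).
\]
The first term integrates to zero, and the second gives the result.
\end{proof}

We turn to the sound. Let $v$ be an integrable divergence-free field and put $\bv=(0,v)$. For finite $A$ and $\Psi$ write
\[
U=e^{\tau L}A=(f,\nabla\phi),\qquad U_1=e^{\tau L}\Psi=(f_1,\nabla\phi_1),\qquad f=\bar f+\tilde f,
\]
where the constant $\bar f$ is the spatial mean of $f$. We normalize $\phi$ to have mean zero, so that $\phi_\tau=\tilde f$ and $f_\tau=\Delta\phi$. Define $F_v(A)=Q(A)+\cT_vA$ by
\begin{align*}
\la Q(A),\Psi\ra&=-2\Av\int U\odot U:\nabla^2\phi_1,\\
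\la\cT_vA,\Psi\ra&=-4\Av\int\bv\odot U:\nabla^2\phi_1 .
\end{align*}
Comparing frequencies, we see that $Q$ maps $\cH_N$ to $\cH_{2N}$ and that $\cT_v$ commutes with every $\Pi_\lambda$.

\begin{prop}\label{av}
The operator $\cT_v$ is skew-symmetric, and
\begin{equation}\label{Q}
\la Q(A),\Psi\ra=-\Av\int\partial_\tau f_1\,(3\tilde f^2+2\bar f\tilde f).
\end{equation}
In particular $\la F_v(A),A\ra=0$. Moreover, the tensor
\[
I=(2\bv+U)\odot U+2U_1\odot(\bv+U)
\]
satisfies
\begin{equation}\label{I}
\Av\int I:\nabla X=0,\qquad \Av\int I:\nabla^2\phi=\tfrac12\la F_v(A),\Psi\ra,
\end{equation}
where $X$ is any smooth divergence-free field independent of $\tau$.
\end{prop}

\begin{proof}
First, $\la\cT_vA,A\ra=-2\Av\int v\cdot\nabla|\nabla\phi|^2=0$. Next we integrate by parts, in space and then in $\tau$:
\begin{align*}
\Av\int U\odot U:\nabla^2\phi_1
&=\Av\int-f_\tau\nabla\phi\cdot\nabla\phi_1+\tfrac12(|\nabla\phi|^2+f^2)\Delta\phi_1\\
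&=\Av\int\tfrac12\partial_\tau f_1|\nabla\phi|^2+f\,\nabla\phi\cdot\nabla f_1 .
\end{align*}
If $p,q,r$ are trigonometric polynomials in $\tau$ that solve the wave equation, then
\[
2\Av\int r\,(p_\tau q_\tau-\nabla p\cdot\nabla q)=\Av\int r\,(\partial_\tau^2-\Delta)(pq)=0.
\]
So we may replace $|\nabla\phi|^2$ by $\tilde f^2$ and $\nabla\phi\cdot\nabla f_1$ by $\tilde f\partial_\tau f_1$. This gives \eqref{Q}. For $\Psi=A$ the integrand in \eqref{Q} is a $\tau$-derivative, so $\la Q(A),A\ra=0$.

If $\dv X=0$, then
\[
\Av\int U\odot U:\nabla X=-\Av\int f_\tau\nabla\phi\cdot X=\Av\int f\nabla f\cdot X=0 .
\]
By polarization the same holds for $U_1\odot U$. Since $\Av\nabla\phi=\Av\nabla\phi_1=0$, the terms of $I$ containing $\bv$ have mean zero. This proves the first identity in \eqref{I}.

In the second identity, the term $(2\bv+U)\odot U$ contributes $-\frac12\la F_v(A),A\ra=0$. The term $2U_1\odot\bv$ contributes $-\frac12\la\cT_v\Psi,A\ra=\frac12\la\cT_vA,\Psi\ra$. Differentiating $\la Q(A),A\ra=0$ in the direction $\Psi$ shows that $2U_1\odot U$ contributes $\frac12\la Q(A),\Psi\ra$.
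\end{proof}

Consequently the truncated equation
\begin{equation}\label{gal}
\dot A=P_NF_v(A),\qquad A\in\cH_N,
\end{equation}
conserves $\|A\|$ and has global solutions. Although $v$ is singular, we have bounds on higher norms that do not involve it.

\begin{cor}\label{bounds}
There is $c_0>0$, depending only on $(\M,g)$, with the following property. Let $A:[0,T]\to\cH_N$ solve \eqref{gal} piecewise, where at finitely many times $v$ may change and $A$ may be replaced by some $e^{\tau L}A$.
\begin{itemize}
\item[(i)] If $g$ is nonresonant, then each $\|\Pi_\lambda A(t)\|$ is constant, and $Q(A(t))\in\cH_N$.
\item[(ii)] For any $g$, if $T\|A(0)\|_3\le c_0$, then
\[
\|A(t)\|_3\le C\|A(0)\|_3,\qquad\|(1-P_N)Q(A(t))\|\le C\|A(0)\|_3^2/N .
\]
\end{itemize}
\end{cor}

\begin{proof}
Neither $\cT_v$ nor the jumps affect the norms $\|\Pi_\lambda A\|$. If $g$ is nonresonant, the term $3\tilde f^2$ does not contribute to \eqref{Q}, because $\tilde f$ and $\partial_\tau f_1$ have only nonzero frequencies. The remaining term vanishes when $\Psi\perp\cH_N$ and when $\Psi=\Pi_\lambda A$. This proves (i).

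In general, \eqref{Q} and integration by parts in $\tau$ give
\begin{align*}
\frac12\frac d{dt}\|L^3A\|^2=-\la Q(A),L^6A\ra
&=3\Av\int\partial_\tau^3f\;\partial_\tau^4(\tilde f^2)\\
&=21\Av\int f_\tau(\partial_\tau^3f)^2\le C\|L^3A\|^3 .
\end{align*}
Here we used $\|f_\tau\|_{L^\infty}\le C\|LA\|_2\le C\|L^3A\|$. Since $\|A\|$ is conserved, the first bound in (ii) follows. Replacing $\Psi$ by $L\Psi$ in \eqref{Q}, we find
\[
\|LQ(A)\|\le\sup_\tau\|\partial_\tau^2(3\tilde f^2+2\bar f\tilde f)\|\le C\|A\|_3^2,
\]
which gives the second bound.
\end{proof}

\section{Energy Estimates at a Fixed Time}

We use three planar results of Jerrard and Spirn. They are also collected in \cite[Theorems B.1, B.4, B.2]{JSm2}. Let $\mathbb D_r\subset\R^2$ be the disc of radius $r$ about $0$. Let $|\mu|_r$ be the supremum of $\la\mu,\eta\ra$ over $\eta\in C_c^\infty(\mathbb D_r)$ with $|\nabla\eta|\le1$.

\begin{lem}[\cite{JS1,JS2}]\label{JS}
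Let $w\in H^1(\mathbb D_r;\mathbb C)$, $d=\pm1$ and $\e\le\min(1,r/3)$, and let $E$ be the Euclidean Ginzburg-Landau energy of $w$ in $\mathbb D_r$.
\begin{itemize}
\item[(a)] If $|J(w)-\pi d\delta_0|_r<r/4$, then, with an absolute constant $C$,
\[
E\ge\pi\ln\frac r\e+\gamma-\frac Cr\Big(\e\sqrt{\ln(r/\e)}+|J(w)-\pi d\delta_0|_r\Big).
\]
\item[(b)] If in addition $E\le\pi\ln(r/\e)+K_0$, there is $\xi\in\mathbb D_{r/2}$ with $|J(w)-\pi d\delta_\xi|_r\le C(K_0)\,\e\ln(r/\e)$.
\item[(c)] If $E\le K_0$, then $|J(w)|_r\le C(K_0)\,\e$.
\end{itemize}
\end{lem}

Each point of $\M$ is the center of an isothermal chart with $g=e^{2\zeta}|dx|^2$ and $\zeta(0)=0$, with uniform bounds. The Dirichlet integral and the Jacobian measure are conformally invariant. Hence the energy on a coordinate disc $\mathbb D_r$ is at least the Euclidean energy with parameter $\e e^{Cr}$, and Lemma \ref{JS} can be used on $\M$.

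\begin{lem}[cf. \cite{JSm}, Proposition 2]\label{loc}
There is $\kappa>0$ such that the following holds. If $z=(a,h)\in\cK_{2K}$, $E_\e(w)\le E_*(z)+2$ and $\|J(w)-\mu_a\|_*\le\kappa$, then there are points $\xi_i$ with
\[
\|J(w)-\mu_\xi\|_*=\Ot(\e),\qquad\dist(\xi_i,a_i)\le C\|J(w)-\mu_a\|_*+\Ot(\e).
\]
\end{lem}

\begin{proof}
Fix $r$ so that the coordinate discs $\mathbb D^i_{2r}$ about the $a_i$ are disjoint, and take $\kappa\ll r$. By Lemma \ref{JS}(a), each $\mathbb D^i_{r/2}$ holds energy at least $\pi|\ln\e|-C$. Therefore each $\mathbb D_r^i$ holds at most $\pi|\ln\e|+C$, and the complement of $\bigcup_i\mathbb D^i_{r/2}$ holds at most $C$. Apply (b) in each $\mathbb D^i_r$, which defines $\xi_i$. Cover the rest of $\M$ by a bounded number of coordinate discs in that complement and apply (c) in them. A partition of unity gives the first estimate. The second follows by testing $\mu_\xi-\mu_a$ with cut-off coordinate functions.
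\end{proof}

The next estimate is a version for surfaces of the coercivity used in \cite{CJ,JS2}.

\begin{prop}\label{coer}
Let $z=(a,h)\in\cK_{2K}$, $v=v_z$ and $\bv=(0,v)$. Suppose that
\[
E_\e(w)\le E_*(z)+2,\qquad\|J(w)-\mu_a\|_*+\|h(w)-h\|\le\delta^2 .
\]
Put $e_0=\pi\ln(\delta/\e)+\gamma$ and
\[
\cD(w)=\frac12\int_{\M_\delta}\big(|\nabla w-iwv|^2+\sigma(w)^2\big)+\sum_i\big|E_\e(w;B_\delta(a_i))-e_0\big| .
\]
Then $\cD(w)=E_\e(w)-E_*(z)+\Ot(\delta)$. Moreover, for every bounded pair $\Psi$,
\begin{equation}\label{lin}
|\la Y(w)-\bv,\Psi\ra|\le C\cD(w)^{1/2}\|\Psi\|+\Ot(\delta)\|\Psi\|_{L^\infty}.
\end{equation}
\end{prop}

\begin{proof}
We have $\|\nabla w\|+\|\sigma(w)\|=\Ot(1)$ and $\||w|-1\|=\Ot(\e)$. Thus, for every measurable $\Omega$,
\begin{equation}\label{small}
\int_\Omega|Y(w)|=\Ot(|\Omega|^{1/2}+\e).
\end{equation}
Let $\psi^\delta$ be $\psi_a$ with $\ln r_i$ replaced by $\ln\delta$ in $B_\delta(a_i)$, and let $v^\delta=\nabla^\perp\psi^\delta+h$. Then $v^\delta=v$ in $\M_\delta$, $|v^\delta|\le C$ in the balls, and $\|\psi^\delta\|_{W^{1,\infty}}\le C/\delta$. With $W_\delta=W(z)+n\pi|\ln\delta|$ we have
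\begin{align*}
\int v\cdot v^\delta&=2\la\mu_a,\psi^\delta\ra+\|h\|^2=2W_\delta,\\
\int j(w)\cdot v^\delta&=2\la J(w),\psi^\delta\ra+\la h(w),h\ra=2W_\delta+O(\delta).
\end{align*}
The balls contribute $\Ot(\delta)$ to both integrals, by \eqref{small} and $|v|\le C/r_i$. Also $\int_{\M_\delta}(|w|^2-1)|v|^2=\Ot(\e/\delta^2)$. Expanding the square, we obtain
\[
\frac12\int_{\M_\delta}\big(|\nabla w-iwv|^2+\sigma(w)^2\big)=E_\e(w;\M_\delta)-W_\delta+\Ot(\delta).
\]
The ball $B_\delta(a_i)$ contains the coordinate disc of radius $\delta e^{-C\delta}$, so Lemma \ref{JS}(a) gives $E_\e(w;B_\delta(a_i))\ge e_0-C\delta$. The absolute values in $\cD(w)$ can therefore be removed at a cost $O(\delta)$. Since $E_*(z)=W_\delta+ne_0$, the first claim follows.

For \eqref{lin} we use \eqref{small} in the balls, and in $\M_\delta$ the identity
\[
j(w)-v=(iw)\cdot(\nabla w-iwv)+\sqrt2\,\e\,\sigma(w)v
\]
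together with the Cauchy-Schwarz inequality.
\end{proof}

To separate the sound from the vortices we divide by a vortex-free map, in the spirit of Lassoued and Mironescu \cite{LM}. For $A=(f,\nabla\phi)$ set
\[
\Gamma[A]=(1+\sqrt2\,\e f)^{1/2}e^{i\phi},\qquad
\cE(u,A)=E_\e(u)-\la Y(u),A\ra+\tfrac12\|A\|^2 .
\]

\begin{lem}\label{split}
Let $\|A\|_{C^1}=\Ot(1)$ and $u=\Gamma[A]w$. If one of $E_\e(u)$, $E_\e(w)$, $\cE(u,A)$ is at most $\Ot(1)$, then so are the others. In that case, with errors measured in $L^1$,
\begin{align}
Y(u)&=Y(w)+A+\Ot(\e),\label{Ysplit}\\
S(u)&=S(w)+2Y(w)\odot A+A\odot A+\Ot(\e).\label{Ssplit}
\end{align}
Furthermore $E_\e(w)=\cE(u,A)+\Ot(\e)$ and
\[
\|J(u)-J(w)\|_*+\|h(u)-h(w)\|=\Ot(\e).
\]
\end{lem}

\begin{proof}
Let $m=1+\sqrt2\,\e f$, so that $\|m-1\|_{C^1}=\Ot(\e)$. Then
\begin{gather*}
\sigma(u)=f+m\sigma(w),\qquad j(u)=m\big(j(w)+|w|^2\nabla\phi\big),\\
\nabla u=\Gamma[A]\Big(\nabla w+iw\nabla\phi+\frac{w\nabla m}{2m}\Big).
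\end{gather*}
These formulas and the bound $\|Y(u)\|_{L^1}\le C(1+E_\e(u))^{3/4}$ give the first assertion. Since $\||w|^2-1\|=\Ot(\e)$, they also give \eqref{Ysplit} and \eqref{Ssplit}. For the energy, integrate half the trace of \eqref{Ssplit} and use \eqref{Ysplit}. For the last estimate, test \eqref{Ysplit} with divergence-free fields.
\end{proof}

\section{Motion Law for Vortices in the Presence of Sound}

Problem \eqref{GP} is globally well posed in $H^1(\M)$, preserves higher regularity and conserves $E_\e$ \cite{BGT}. We drop the superscript $\e$ when $\e$ is fixed. The laws for mass and momentum form a forced wave equation.

\begin{prop}\label{wave}
A solution of \eqref{GP} satisfies, in the sense of distributions,
\begin{equation}\label{Yeq}
\partial_tY(u)=\frac{\sqrt2}\e LY(u)+\Big(0,\ 2\dv S(u)-\frac\e{\sqrt2}\nabla\Delta\sigma(u)\Big).
\end{equation}
\end{prop}

\begin{proof}
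By approximation we may assume that $u$ is smooth. The first component is $\partial_t|u|^2=2\dv j$. For the second, write $j_t=2(iu_t)\cdot\nabla u-\nabla(u\cdot iu_t)$ and insert the following consequences of \eqref{GP}:
\begin{align*}
(iu_t)\cdot\nabla u&=\dv(\nabla u\otimes\nabla u)-\tfrac12\nabla(|\nabla u|^2+\sigma^2),\\
u\cdot iu_t&=\frac\e{\sqrt2}\Delta\sigma-|\nabla u|^2-\frac{\sqrt2}\e\sigma-2\sigma^2.\qedhere
\end{align*}
\end{proof}

We first follow a solution for a time $\ell$. Let $N$ satisfy
\begin{equation}\label{N}
N\le\e^{-\nu},\qquad\gap_N\ge\e^\nu .
\end{equation}
Then the dimension of $\cH_{2N}$ is $\Ot(1)$ by Weyl's law. On this space any fixed $C^k$ norm is at most $\Ot(1)$ times the $L^2$ norm.

\begin{defi}\label{adm}
A triple $(u,z,A)$ is admissible if $z=(a,h)\in\cK_{2K}$, $A\in\cH_N$, and
\[
h(u)=h,\qquad\|J(u)-\mu_a\|_*\le\ell\delta,\qquad\|A\|_s\le\e^{-\nu},
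\]
and if its defect $D=(\cE(u,A)-E_*(z))_+$ is at most $1$.
\end{defi}

\begin{prop}\label{onestep}
Let $u$ solve \eqref{GP}, and let $(u(0),z,A)$ be admissible with defect $D$. Let $A(t)$ solve \eqref{gal} with $v=v_z$ and $A(0)=A$, and put $A^+=e^{\sqrt2\ell L/\e}A(\ell)$. Then for $0\le t\le\ell$,
\begin{gather}
\|J(u(t))-\mu_a\|_*+\|h(u(t))-h\|=\Ot(\ell),\label{c1}\\
\|P_{2N}Y(u(t))-e^{\tau L}A\|^2\le CD+\Ot(\delta).\label{c2}
\end{gather}
There is a state $z^+=(a^+,h(u(\ell)))$ with $\|J(u(\ell))-\mu_{a^+}\|_*\le\ell\delta$ and
\begin{equation}\label{c3}
\dist(z^+,\Phi_\ell z)\le C\ell D+\Ot(\ell\delta).
\end{equation}
Finally,
\begin{multline}\label{c4}
\cE(u(\ell),A^+)-\cE(u(0),A)\\
\le C\ell(1+\|A\|_s)D+\ell\|(1-P_N)Q(A)\|^2+\Ot(\ell\delta).
\end{multline}
\end{prop}

\begin{proof}
Throughout the proof $0\le t\le\ell$, and $z$ and $A$ are frozen. We write $\bv=(0,v)$ and
\begin{gather*}
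U=e^{\tau L}A=(f,\nabla\phi),\qquad w(t)=u(t)/\Gamma[U],\\
R(t)=Y(u(t))-\bv-U,\qquad b=P_{2N}R(0).
\end{gather*}

\step{1: Rough bounds.}
By Lemma \ref{split} the conserved energy $E_\e(u)$ is $\Ot(1)$. Since $H^3\subset C^1$, the forcing in \eqref{Yeq} is $\Ot(1)$ in $H^{-3}$. Duhamel's formula gives, in $H^{-3}$,
\begin{equation}\label{duh}
Y(u(t))=e^{\tau L}Y(u(0))+\Ot(\ell),\qquad R(t)=e^{\tau L}R(0)+\Ot(\ell).
\end{equation}
It follows that $h(u(t))=h+\Ot(\ell)$ and, by Lemma \ref{split}, that
\[
E_\e(w(t))=\cE(u(0),A)+\Ot(\ell)\le E_*(z)+D+\Ot(\ell).
\]
It also follows that
\begin{equation}\label{Jt}
\la J(u(t))-J(u(0)),\eta\ra=\Ot(\ell)\|\eta\|_4 .
\end{equation}
Mollify a Lipschitz test function at scale $\ell^{1/4}$ and use $\|J(u)\|_{L^1}=\Ot(1)$. This gives $\|J(u(t))-\mu_a\|_*=\Ot(\ell^{1/4})$. So Lemma \ref{loc} applies to $w(t)$ and yields points $\xi_i(t)$ near $a_i$ with
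\begin{equation}\label{xi}
\|J(u(t))-\mu_{\xi(t)}\|_*=\Ot(\e),\qquad\dist(\xi_i(t),a_i)=\Ot(\ell).
\end{equation}
The second bound follows from the first, admissibility, and \eqref{Jt} for smooth cut-off coordinate functions. This proves \eqref{c1}.

Proposition \ref{coer} now applies to $w(t)$ and the frozen state $z$, so
\begin{equation}\label{Dw}
\cD(w(t))\le D+\Ot(\delta).
\end{equation}
By \eqref{Ysplit}, $R=Y(w)-\bv+\Ot(\e)$ in $L^1$. In particular $\|b\|_{L^\infty}=\Ot(1)$. Since $\|b\|^2=\la R(0),b\ra$, estimate \eqref{lin} gives
\begin{equation}\label{b}
\|b\|^2\le CD+\Ot(\delta).
\end{equation}
Together with \eqref{duh}, this proves \eqref{c2}.

\step{2: Removing the shear at the cores.}
Our aim in Steps 2--4 is to compute $\int_0^\ell\int S(u):\nabla X$ in two cases:
\begin{itemize}
\item[(V)] $X$ is smooth, divergence-free and independent of time, with $\|X\|_{C^4}\le C$;
\item[(S)] $X=\nabla\phi(\tau)$.
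\end{itemize}
Let $\Lambda=\sup_\tau\|X\|_{C^1}$. Then $\Lambda\le C$ in case (V). In case (S) we have $\Lambda\le C\|A\|_s$, because $s>2$.

Take oriented normal coordinates $x$ at $a_i$. A linear vector field with zero trace is the skew gradient of a unique quadratic form. Let $p_i(\tau,x)$ be the quadratic form for which $\nabla\nabla^\perp p_i(a_i)$ is the trace-free symmetric part of $\nabla X(a_i)$. Fix a cut-off $\chi_0$ equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. Put $q=\sum_i\chi_0(r_i/\delta)p_i$, and let $\Xi$ be the symmetric part of $\nabla(X-\nabla^\perp q)$. Then
\begin{equation}\label{Xi}
\begin{gathered}
|\Xi|\le C\Lambda,\qquad|\nabla^k\Xi|=\Ot(\delta^{-k})\quad(k\le3),\\
\Xi=\tfrac12\dv X(a_i)\,g+\Ot(\delta)\quad\mbox{in }B_\delta(a_i).
\end{gathered}
\end{equation}
Testing \eqref{Yeq} with $(0,\nabla^\perp q)$ gives
\[
\int S(u):\nabla\nabla^\perp q=-\frac d{dt}\la J(u),q\ra+\frac{\sqrt2}\e\la J(u),q_\tau\ra .
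\]
Both $q$ and $q_\tau$ are $\Ot(\delta)$ in $W^{1,\infty}$ and are $\Ot(r_i^2)$ near $a_i$. By \eqref{xi}, their pairings with $J(u)$ are $\Ot(\e\delta+\ell^2)=\Ot(\e\delta)$. Hence
\begin{equation}\label{shear}
\frac1\ell\int_0^\ell\!\!\int S(u):\nabla X=\frac1\ell\int_0^\ell\!\!\int S(u):\Xi+\Ot(\delta).
\end{equation}

\step{3: Expansion of the stress.}
Recall that $\frac12\operatorname{tr}S$ is the energy density. By \eqref{Xi} and \eqref{Dw},
\begin{align*}
\int_{B_\delta(a_i)}S(w):\Xi&=\dv X(a_i)\,E_\e(w;B_\delta(a_i))+\Ot(\delta)\\
&=e_0\dv X(a_i)+O(\Lambda D)+\Ot(\delta).
\end{align*}
In $\M_\delta$ we use the identity
\begin{align*}
S(w)={}&v\otimes v+2(Y(w)-\bv)\odot\bv\\
&+(\nabla w-iwv)\otimes(\nabla w-iwv)+\tfrac12\sigma(w)^2g-\sqrt2\,\e\,\sigma(w)\,v\otimes v.
\end{align*}
Its second line, paired with $\Xi$, contributes $O(\Lambda D)+\Ot(\delta)$.

Let $\chi:\M\to[0,1]$ be smooth, equal to $0$ in the balls $B_\delta(a_i)$ and to $1$ outside the balls $B_{\delta+\delta^3}(a_i)$, with $|\nabla^k\chi|\le C\delta^{-3k}$ for $k\le3$. The transition layers have area $O(\delta^4)$, and $|v|\le C/\delta$ in them. By \eqref{small}, we may replace the indicator function of $\M_\delta$ by $\chi$ in the term linear in $Y(w)-\bv$, at a cost $\Ot(\delta)$. Using \eqref{Ysplit} and \eqref{Ssplit}, we arrive at
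\begin{equation}\label{exp}
\int S(u):\Xi=c_1(\tau)+c_2(\tau)+\la R(t),Z(\tau)\ra+O(\Lambda D)+\Ot(\delta).
\end{equation}
Here
\[
c_1=e_0\sum_i\dv X(a_i)+\int_{\M_\delta}v\otimes v:\Xi,\qquad c_2=\int(2\bv+U)\odot U:\Xi,
\]
and the smooth pair $Z$ is defined by
\[
\la\Psi,Z\ra=2\int\Psi\odot(\chi\bv+U):\Xi\qquad\mbox{for all pairs }\Psi .
\]
Since $|\nabla^kv|\le C\delta^{-1-k}$ in $\M_\delta$ for $k\le3$, we have $\sup_\tau\|Z\|_3=\Ot(\delta^{-10})$.

\step{4: Averaging.}
The functions $c_1,c_2$ are trigonometric polynomials of size $\Ot(1)$ with $\Ot(1)$ terms. Their frequencies are sums of at most three elements of $\Sigma\cap[-N,N]$. By \eqref{N}, their averages over $0\le t\le\ell$ differ from $\Av c_1$ and $\Av c_2$ by $\Ot(\e/\ell)$.

Similarly $Z=\sum_\omega e^{i\omega\tau}Z_\omega$ has $\Ot(1)$ terms, each $\omega$ is a sum of two elements of $\Sigma\cap[-N,N]$, and $\|Z_\omega\|_3\le\sup_\tau\|Z\|_3$. Let $Z^\sharp=\Av e^{-\tau L}Z$, which is the sum of the projections of the $Z_\omega$ onto $\ker(L-i\omega)$. The distance from $\omega$ to $\Sigma\setminus\{\omega\}$ is at least $\gap_N$. The spectral theorem therefore gives
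\[
\Big\|\frac1\ell\int_0^\ell e^{-\tau L}Z\,dt-Z^\sharp\Big\|_3=\Ot\Big(\frac\e\ell\,\delta^{-10}\Big)=\Ot(\delta^2).
\]
By \eqref{duh} and $\ell\delta^{-10}=\delta^8$, the time average of $\la R,Z\ra$ is $\la R(0),Z^\sharp\ra+\Ot(\delta^2)$.

Now $Z^\sharp=P_{2N}Z^\sharp+(0,\nabla^\perp\eta+k)$ with $k$ harmonic and $\|\eta\|_{W^{1,\infty}}=\Ot(\delta^{-10})$. By admissibility, the pairing of $R(0)$ with the last summand is $2\la J(u(0))-\mu_a,\eta\ra=\Ot(\delta^9)$. What remains is
\[
\la b,Z^\sharp\ra=2\Av\int e^{\tau L}b\odot(\chi\bv+U):\Xi .
\]
In this expression and in $c_2$ we replace $\chi$ by $1$ and $\Xi$ by $\nabla X$. The integrands change only in the balls $B_{2\delta}(a_i)$, where they are $\Ot(1/r_i)$, so the cost is $\Ot(\delta)$. Combining this with \eqref{shear} and \eqref{exp}, we obtain
\begin{equation}\label{key}
\frac1\ell\int_0^\ell\!\!\int S(u):\nabla X=\Av c_1+\Av\int I:\nabla X+O(\Lambda D)+\Ot(\delta),
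\end{equation}
where $I$ is the tensor of Proposition \ref{av} with $\Psi=b$.

\step{5: The vortices.}
In case (V) the term with $I$ vanishes by \eqref{I}. We evaluate $c_1$ by applying Proposition \ref{pv} to $X-\nabla^\perp q$, which is bounded in $C^1$ and agrees with $X$ at the $a_i$. Then \eqref{Yeq} and \eqref{key} give
\[
\int\big(j(u(\ell))-j(u(0))\big)\cdot X=-4\pi\ell\sum_id_iV_i^\perp\cdot X(a_i)+O(\ell D)+\Ot(\ell\delta).
\]
Set $a^+=\xi(\ell)$. By \eqref{xi}, $\|J(u(\ell))-\mu_{a^+}\|_*\le\ell\delta$, and the left side equals $\int(v_{z^+}-v_z)\cdot X+O(\ell\delta)$. Comparison with \eqref{odeweak} yields
\[
\int(v_{z^+}-v_{\Phi_\ell z})\cdot X=O(\ell D)+\Ot(\ell\delta).
\]
Let $X$ run through an orthonormal basis of harmonic fields and the skew gradients of cut-off normal coordinates at the $a_i$. The corresponding functions $z'\mapsto\int v_{z'}\cdot X$ are coordinates near $z$, with uniform bounds. This proves \eqref{c3}.

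\step{6: The sound.}
In case (S) we have $\Av c_1=0$, because $c_1$ is a fixed linear functional of $X$ and $\Av X=0$. Test \eqref{Yeq} with $U$. The terms containing $L$ cancel, and \eqref{key} and \eqref{I} give
\[
\la Y(u(t)),U\ra\Big|_{t=0}^{t=\ell}=-\ell\la F_v(A),b\ra+O(\ell\Lambda D)+\Ot(\ell\delta).
\]
The right side of \eqref{gal} is a polynomial on $\cH_N$ with coefficients $\Ot(1)$. Thus $A(\ell)=A+\ell P_NF_v(A)+\Ot(\ell^2)$ in $H^3$. By \eqref{duh} and $\la A,F_v(A)\ra=0$,
\begin{align*}
\la Y(u(\ell)),A^+-U|_{t=\ell}\ra&=\ell\la Y(u(0)),P_NF_v(A)\ra+\Ot(\ell^2)\\
&=\ell\la b,P_NF_v(A)\ra+\Ot(\ell^2).
\end{align*}
Now $E_\e(u)$ is conserved, $\|A^+\|=\|A\|$, and $\cT_vA\in\cH_N$. Adding the two identities, we get
\[
\cE(u(\ell),A^+)-\cE(u(0),A)=\ell\la(1-P_N)Q(A),b\ra+O(\ell\Lambda D)+\Ot(\ell\delta).
\]
Estimate \eqref{c4} follows from \eqref{b}.
\end{proof}

Iteration gives an estimate at fixed $\e$.

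\begin{thm}\label{stab}
There is $C_*$, depending only on $\M,g,n,s,K$, with the following property. Let $u$ solve \eqref{GP} with datum $u_0\in H^1$, let $z(t)=(a(t),h(t))\in\cK_K$ solve \eqref{ode} on $[0,T]$, and let $A^0\in\cH_N$ with $N$ as in \eqref{N}. Assume one of the following.
\begin{itemize}
\item[(i)] The metric is nonresonant. In this case put $\rho=0$.
\item[(ii)] $s=3$ and $T\|A^0\|_3\le c_0$. In this case put $\rho=\|A^0\|_3^2/N$.
\end{itemize}
Define
\begin{align*}
\theta&=\|J(u_0)-\mu_{a(0)}\|_*+\|h(u_0)-h(0)\|+\big(\cE(u_0,A^0)-E_*(z(0))\big)_+,\\
\Theta&=e^{C_*(1+T)(1+\|A^0\|_s)}\big(\theta+\rho^2+\e^{1/31}\big).
\end{align*}
If $\Theta\le1$, then for all $t\in[0,T]$,
\[
\|J(u(t))-\mu_{a(t)}\|_*+\|h(u(t))-h(t)\|\le\Theta .
\]
In case (i) we also have $\big|\|\Pi_\lambda Y(u(t))\|-\|\Pi_\lambda A^0\|\big|\le\Theta^{1/2}$ for $\lambda\le N^2$.
\end{thm}

\begin{proof}
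If $C_*$ is large, then $\Theta\le1$ forces $\e$ and $\theta$ to be small and $\|A^0\|_s\le|\ln\e|$. By Lemma \ref{split}, we can apply Lemma \ref{loc} to $u_0/\Gamma[A^0]$. With the resulting points $\xi$ put $z^0=(\xi,h(u_0))$. Since $W$ is Lipschitz on $\cK_{2K}$, the triple $(u_0,z^0,A^0)$ is admissible, and its defect satisfies
\[
D_0+\dist(z^0,z(0))\le C\theta+\Ot(\e).
\]

Suppose that we have constructed admissible triples $(u(k\ell),z^k,A^k)$, with defects $D_k$, up to some index $k$ with $(k+1)\ell\le T$. Let $z^{k+1}$ and $A^{k+1}$ be the state $z^+$ and the profile $A^+$ of Proposition \ref{onestep}. Corollary \ref{bounds} gives
\[
\|A^k\|_s+\|A^{k+1}\|_s\le C\|A^0\|_s,\qquad\|(1-P_N)Q(A^k)\|\le C\rho .
\]
Since $\Phi_\ell$ conserves $W$, estimate \eqref{c3} implies
\[
|E_*(z^{k+1})-E_*(z^k)|\le C\ell D_k+\Ot(\ell\delta).
\]
Also, $\Phi_\ell$ expands distances between nearby points of $\cK_{2K}$ by a factor at most $1+C\ell$. By \eqref{c3} and \eqref{c4}, the numbers $y_k=D_k+\dist(z^k,z(k\ell))$ therefore satisfy
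\[
y_{k+1}\le\big(1+C\ell(1+\|A^0\|_s)\big)y_k+C\ell(\rho^2+\e^{1/31}).
\]
It follows that
\[
y_{k+1}\le Ce^{CT(1+\|A^0\|_s)}(\theta+\rho^2+\e^{1/31}).
\]
For $C_*$ large the right side is an arbitrarily small multiple of $\Theta\le1$. So the new triple is admissible, and the construction continues as long as $k\ell\le T$. The conclusions follow from \eqref{c1}, \eqref{c2} and Corollary \ref{bounds}(i).
\end{proof}

We now state our assumptions on a family of initial data $u_0^\e\in H^1$. We suppose that there are a state $z(0)$ and a profile $A_0\in\cH$ such that, as $\e\to0$,
\begin{gather}
\|J(u_0^\e)-\mu_{a(0)}\|_*\to0,\label{A1}\\
Y(u_0^\e)\to(0,v_{z(0)})+A_0\quad\mbox{in the sense of distributions},\label{A2}\\
E_\e(u_0^\e)\le E_*(z(0))+\tfrac12\|A_0\|^2+o(1).\label{A3}
\end{gather}

\begin{rk}\label{data}
If $w^\e$ satisfies \eqref{aem} and \eqref{A1}, and $h(w^\e)\to h(0)$, then it satisfies \eqref{A2} with $A_0=0$, by Lemma \ref{loc} and Proposition \ref{coer}. So the data of \cite{CS} are included. By Lemma \ref{split}, $\Gamma[A_0]w^\e$ then satisfies \eqref{A1}--\eqref{A3} for any $A_0\in\cH\cap H^s$. A diagonal argument gives data for every $A_0\in\cH$.

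Such $w^\e$ exist whenever the periods of $v_{z(0)}$ lie in $2\pi\mathbb Z$, which is automatic in genus zero. Indeed, $v_{z(0)}=j(u_*)$ for an $S^1$-valued map $u_*$, and one uses the usual construction: in $B_{\sqrt\e}(a_i)$, multiply $u_*$ by $F(r_i/\e)/F(\e^{-1/2})$, where $F$ is the modulus of the planar radial vortex. The errors in the energy, and in $Y$ measured in $L^1$, are $O(\sqrt\e)$.
\end{rk}

Let $\mathcal G$ be the set of $A_0\in\cH$ for which there is $s>2$ such that
\begin{equation}\label{G}
\inf\big\{e^{k\|A\|_s}\|A_0-A\|:A\mbox{ finite}\big\}=0\qquad\mbox{for every }k\ge1 .
\end{equation}
Taking $A=P_NA_0$ shows that $\mathcal G$ contains $\cH\cap H^s$ for all $s>2$. It is also residual in $\cH$, since it contains the intersection over $k\in\mathbb N$ of the dense open sets
\[
\bigcup_{A\ \rm finite}\big\{A_0:\|A_0-A\|<k^{-1}e^{-k\|A\|_3}\big\}.
\]
(A similar use of Baire's theorem is made for the Euler equations in \cite[Chapter 4]{Li}.) We come to the main result.

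\begin{thm}\label{main}
Let $u^\e$ solve \eqref{GP} with data satisfying \eqref{A1}--\eqref{A3}. Suppose that the solution $z(t)=(a(t),h(t))$ of \eqref{ode} exists, without collisions, on $[0,T]$. Assume that either
\begin{itemize}
\item[(i)] $g$ is nonresonant and $A_0\in\mathcal G$, for instance $A_0\in H^s$ with $s>2$; or
\item[(ii)] $g$ is arbitrary and $T\|A_0\|_3\le c_0$.
\end{itemize}
Then, as $\e\to0$,
\[
\sup_{0\le t\le T}\Big(\Big\|J(u^\e(t))-\pi\sum_{i=1}^nd_i\delta_{a_i(t)}\Big\|_*+\|h(u^\e(t))-h(t)\|\Big)\to0 .
\]
In case (i) the sound keeps its energy spectrum: for every $\lambda$, $\|\Pi_\lambda Y(u^\e(t))\|\to\|\Pi_\lambda A_0\|$ uniformly on $[0,T]$.
\end{thm}

\begin{proof}
Choose $K$ with $z([0,T])\subset\cK_K$. Fix $N$ and $A^0\in\cH_N$. Then \eqref{N} holds for small $\e$. By \eqref{A1}--\eqref{A3}, the quantity $\theta$ of Theorem \ref{stab} satisfies
\[
\limsup_{\e\to0}\theta\le\tfrac12\|A_0\|^2-\la A_0,A^0\ra+\tfrac12\|A^0\|^2=\tfrac12\|A_0-A^0\|^2 .
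\]
Hence
\[
\limsup_{\e\to0}\Theta\le e^{C_*(1+T)(1+\|A^0\|_s)}\big(\tfrac12\|A_0-A^0\|^2+\rho^2\big).
\]
In case (i), $\rho=0$, and by \eqref{G} we can choose $A^0$ to make the right side arbitrarily small, with $N$ as large as we wish. In case (ii) we achieve the same by taking $s=3$, $A^0=P_NA_0$ and $N$ large. The conclusions now follow from Theorem \ref{stab}.
\end{proof}

\section{Nonresonant Metrics and Sound of Large Amplitude on $S^2$}

We first show that case (i) of Theorem \ref{main} covers the round sphere and most metrics on every surface.

\begin{prop}\label{sphere}
The unit sphere is nonresonant, and $\gap_N\ge1/5$ for all $N$.
\end{prop}

\begin{proof}
The positive frequencies are $\sqrt{l(l+1)}$, $l\ge1$, and
\[
0<l+\tfrac12-\sqrt{l(l+1)}\le\tfrac32-\sqrt2<\tfrac1{11}.
\]
A signed sum of three of them is within $3/11$ of $\mathbb Z+\frac12$, so its modulus exceeds $1/5$. A nonzero signed sum of one or two of them has modulus at least $10/11$.
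\end{proof}

\begin{prop}\label{generic}
The nonresonant metrics form a residual subset of the space of smooth metrics on $\M$.
\end{prop}

\begin{proof}
Let $\lambda_1\le\lambda_2\le\dots$ be the positive eigenvalues. They depend continuously on $g$. It suffices to show, for fixed $i,j,k$, that the identity $\sqrt{\lambda_i}+\sqrt{\lambda_j}=\sqrt{\lambda_k}$ cannot hold on a nonempty open set of metrics. Such a set would contain a metric $g$ with simple spectrum, since these metrics are dense \cite{U,BU}. Let $\varphi_l$ be its normalized eigenfunctions. Along $e^{2t\zeta}g$, the derivative of $\sqrt{\lambda_l}$ at $t=0$ is $-\sqrt{\lambda_l}\int\zeta\varphi_l^2$. As $\zeta$ is arbitrary, we get
\[
\sqrt{\lambda_i}\,\varphi_i^2+\sqrt{\lambda_j}\,\varphi_j^2=\sqrt{\lambda_k}\,\varphi_k^2\qquad\mbox{on }\M .
\]
Thus $\varphi_i$ vanishes wherever $\varphi_k$ does, and each nodal domain of $\varphi_i$ lies in a nodal domain of $\varphi_k$. The first Dirichlet eigenvalues of these domains are $\lambda_i$ and $\lambda_k$. Domain monotonicity gives $\lambda_i\ge\lambda_k$, which contradicts $\sqrt{\lambda_k}-\sqrt{\lambda_i}=\sqrt{\lambda_j}>0$.
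\end{proof}

On the sphere there are no small divisors, so the cut-off $N$ can be a negative power of $\e$. This allows the profile to grow as $\e\to0$.

\begin{thm}\label{large}
Let $\M=S^2$, $s>2$ and $\beta>0$. There are $c,\alpha,\e_0>0$, depending only on $n,s,K,\beta$, such that the following holds for $\e<\e_0$. Let $z(t)\in\cK_K$ solve \eqref{ode} on $[0,T]$, and let $A_0\in\cH$ satisfy
\[
(1+T)(1+\|A_0\|_s)\le c|\ln\e| .
\]
Let $u$ solve \eqref{GP} with a datum $u_0$ such that
\begin{gather*}
\|J(u_0)-\mu_{a(0)}\|_*+\|Y(u_0)-(0,v_{z(0)})-A_0\|_*\le\e^\beta,\\
E_\e(u_0)\le E_*(z(0))+\tfrac12\|A_0\|^2+\e^\beta .
\end{gather*}
Then $\|J(u(t))-\mu_{a(t)}\|_*\le\e^\alpha$ for all $t\in[0,T]$.
\end{thm}

\begin{proof}
Take $N=\e^{-\nu}$ and $A^0=P_NA_0$. Condition \eqref{N} holds by Proposition \ref{sphere}. For $c\le1$ we have $\|A^0\|_{C^1}\le C|\ln\e|$ and $\|A_0-A^0\|\le N^{-2}|\ln\e|$. Therefore
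\[
\theta\le C\e^\beta|\ln\e|+\tfrac12\|A_0-A^0\|^2\le C|\ln\e|^2(\e^\beta+\e^{4\nu}).
\]
Let $3\alpha=\min(\beta,4\nu,1/31)$ and $c=\min(1,\alpha/C_*)$. Then $\Theta\le C|\ln\e|^2\e^{2\alpha}\le\e^\alpha$ for small $\e$, and Theorem \ref{stab}(i) applies.
\end{proof}

\begin{rk}
The data $\Gamma[A_0]w^\e$ built in Remark \ref{data} satisfy these hypotheses with $\beta=1/3$. For fixed $T$ we may take $A_0$ to be a small multiple of $|\ln\e|$ times a fixed smooth profile. The excess energy is then of order $|\ln\e|^2$. This would be enough to create a number of new, well separated vortex pairs of order $|\ln\e|$, yet the vorticity follows the original $n$ point vortices.
\end{rk}

Two cases are not settled here. The first is excess energy that is lost in the weak limit \eqref{A2}, for instance energy carried at wavelengths of order $\e$. For such data Theorem \ref{stab} only bounds the deviation from \eqref{ode} by a multiple of the lost energy, provided this is small. The second concerns resonant metrics, such as flat tori, beyond the time in Theorem \ref{main}(ii). There \eqref{Q} is a nonlinearity of Burgers type, and one expects the acoustic profile to lose the regularity that our argument needs.

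\end{document}
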